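\documentclass[a4paper,10pt]{amsart}

\usepackage{amsthm,amssymb,amsmath}
\usepackage{lmodern}
\usepackage[english]{babel}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Hm}{\mathsf{H}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\id}{\mathrm{id}}

\title[Critical graphs of large girth]{Critical graphs of large girth: a dichotomy for the problems of Dirac and Erd\H{o}s}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $H$ be any non-bipartite graph. We prove that for every $g$ and every sufficiently large $n$ there is an $n$-vertex graph $G$ of girth greater than $g$ such that $G-v$ is $H$-colorable for every vertex $v$, while $G$ remains non-$H$-colorable after deleting up to $n^{c/g}$ edges at every vertex. Here $c>0$ depends only on $H$. We also obtain edge-critical graphs of girth greater than $g$ and minimum degree at least $n^{c/g}$. Both statements fail for every bipartite $H$, and both are optimal up to the value of $c$. For complete $H$, this solves problems of Dirac and Erd\H{o}s on color-critical graphs within the graphs of any prescribed girth.
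\end{abstract}

\maketitle

\section{Introduction}

Most proofs about graph coloring examine a minimal obstruction, and so it matters what minimality does and does not imply. Given a graph $H$, an \emph{$H$-coloring} of a graph $G$ is a homomorphism from $G$ to $H$. Suppose that $G$ has no $H$-coloring. We call $G$ \emph{$H$-vertex-critical} if $G-v$ is $H$-colorable for every vertex $v$, and \emph{$H$-edge-critical} if all its proper subgraphs are $H$-colorable. A set $R\subseteq E(G)$ is \emph{critical} if $G-R$ is $H$-colorable. For $H=K_{k-1}$ these are the classical notions for $k$-chromatic graphs.

In 1970, Dirac conjectured that for every $k\ge 4$ some $k$-chromatic vertex-critical graph has no critical edge. Erd\H{o}s~\cite{erdos} then asked whether, for every $r$, one can even exclude all critical sets of at most $r$ edges, and how fast $r$ may grow with the order $n$ of the graph; see \cite[Problem~5.14]{jensentoft}. Following work of Brown~\cite{brown} and Lattanzio~\cite{lattanzio}, Jensen~\cite{jensen} confirmed Dirac's conjecture for $k\ge5$. Martinsson and Steiner~\cite{ms} answered Erd\H{o}s' question when $k$ is large in terms of $r$, and Skottova and Steiner~\cite{ss} did so for all $k\ge5$, with $r=\Omega(n^{1/3})$. The case $k=4$ is recorded as open in~\cite{ss} and~\cite{ferudun}. A companion problem of Erd\H{o}s asks how large the minimum degree of an edge-critical graph can be \cite[Problem~5.2]{jensentoft}. Simonovits~\cite{simonovits} and Toft~\cite{toft72} showed that it is unbounded already for $k=4$.

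The vertex-critical graphs in these papers are full of short cycles, and their analysis is specific to complete graphs $H$. Since the chromatic number itself can be large in a graph that looks like a tree near every vertex~\cite{erdos59}, one would like to know whether the gap between the two kinds of criticality needs any local structure, and which coloring problems exhibit it. The usual ways of removing short cycles or changing the target do not answer this. A sparse random blow-up has many superfluous vertices, and deleting them gives up all control of degrees and of critical edges. Replacing edges by gadgets only moves the problem to the inner vertices of the gadgets.

\medskip
\paragraph{\textbf{Our contribution.}} We show that no local structure is needed, and that both problems have a positive answer for every non-bipartite target. For a set $R$ of edges, let $\Delta(R)$ be the largest number of its edges at one vertex.

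\begin{theorem}\label{thm:vertex}
For every non-bipartite graph $H$ there is $c>0$ such that for all integers $g\ge3$ and $n\ge c^{-g}$ there exists an $H$-vertex-critical graph $G$ of order $n$ and girth greater than $g$ in which no set $R\subseteq E(G)$ with $\Delta(R)\le n^{c/g}$ is critical.
\end{theorem}

\begin{theorem}\label{thm:edge}
For every non-bipartite graph $H$ there is $c>0$ such that for all integers $g\ge3$ and $n\ge c^{-g}$ there exists an $H$-edge-critical graph of order $n$, girth greater than $g$ and minimum degree at least $n^{c/g}$.
\end{theorem}

In particular, for all $k\ge4$, $r$ and $g$, there is a $k$-chromatic vertex-critical graph of girth greater than $g$ which remains $k$-chromatic when any $r$ edges are removed. We know of no earlier examples of large girth in either theorem, for any $H$.

If $H$ is bipartite and has an edge, the critical graphs of either kind are just the odd cycles. So the dividing line is the same as in the theorem of Hell and Ne\v{s}et\v{r}il~\cite{hn} on the complexity of $H$-coloring. Moreover, by the Moore bound, a graph of girth greater than $g$ has a vertex of degree at most $n^{1/\lfloor g/2\rfloor}+1$, and in a vertex-critical graph the edges at this vertex form a critical set. Hence both theorems are optimal up to the value of $c$. We do not determine the best $c$, and for $k\ge 5$ without a girth condition our exponent is smaller than that of~\cite{ss}.

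Both theorems come from a single construction in which all critical sets of small maximum degree can be described.

\begin{theorem}\label{thm:main}
For every non-bipartite graph $H$ there is $C>1$ with the following property. For all integers $g\ge3$, $d\ge C$, $1\le r\le d$ and $n\ge d^{Cg}$, there are an $n$-vertex graph $G$ of girth greater than $g$ and a family $\mathcal S$ of edge-disjoint stars in $G$, each with $r$ edges and a designated center, such that:
\begin{enumerate}[label=(\roman*)]
\item every vertex is the center of exactly $d$ stars of $\mathcal S$;
\item $G-E(S)$ is $H$-colorable for every $S\in\mathcal S$;
\item if $\Delta(R)\le d/C$ and $R\subseteq E(G)$ contains the edge-set of no star of $\mathcal S$, then $G-R$ is not $H$-colorable.
\end{enumerate}
\end{theorem}

The idea is to force every coloring to select a cell in one of several grids, to place one vertex in every cell, and to make the selected vertex impossible to color. There are many more cells than rows and columns, so there is room to place all vertices of the selecting mechanism in cells of their own. For this to work, every vertex of the mechanism must be free to change its color in some of the intended colorings, although the mechanism as a whole is rigid. We obtain such a graph by a topological argument (Lemma~\ref{lem:frame}).

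Several ingredients are borrowed. Making quadratically many objects critical through two independent choices goes back to Toft's dense critical graphs~\cite{toft70}. We remove short cycles in the spirit of the sparse incomparability lemma of Ne\v{s}et\v{r}il and R\"odl~\cite{nr}. The spaces we use originate in work of Lov\'asz~\cite{lovasz}. Our use of retracts and of the Lefschetz number is inspired by the topological proof of the Hell--Ne\v{s}et\v{r}il theorem by Meyer and Opr\v{s}al~\cite{mo}, which builds on work of Larose and Z\'adori~\cite{lz}.

\medskip
\paragraph{\textbf{Notation.}} Graphs are finite and simple, and $[t]=\{1,\dots,t\}$. A \emph{bigraph} $P$ is a bipartite graph with at least one edge and a fixed bipartition $(P_0,P_1)$. A vertex $x\in P_\sigma$ has \emph{side} $s(x)=\sigma\in\Z_2$. A \emph{morphism} of bigraphs is a side-preserving homomorphism, and a \emph{retract} is the image of an idempotent endomorphism. In the power $G^k$ of a graph, two tuples are adjacent if they are adjacent in every coordinate. The power $P^k$ of a bigraph has sides $P_0^k$ and $P_1^k$, and the same adjacency rule. For a graph $G$, let $B(G)$ be the bigraph on $V(G)\times\Z_2$ with $(u,0)$ adjacent to $(v,1)$ whenever $uv\in E(G)$, and let $\pi\colon B(G)\to G$ be the projection. A homomorphism $\psi$ from a bigraph $P$ to $G$ corresponds to the morphism $\hat\psi\colon P\to B(G)$, $x\mapsto(\psi(x),s(x))$.

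\section{Proof of Theorems~\ref{thm:vertex}, \ref{thm:edge} and~\ref{thm:main}}

Fix a non-bipartite graph $H$. Deleting its bipartite components does not change which graphs are $H$-colorable, so we assume that there are none. Then $B(H')$ is connected for every component $H'$ of $H$.

For a bigraph $P$, consider the pairs $(A_0,A_1)$ of non-empty sets $A_\sigma\subseteq P_\sigma$ such that $A_0$ is completely joined to $A_1$, ordered by inclusion. Let $X(P)$ be the order complex of this poset. It is connected if $P$ is. A morphism $e$ induces a continuous map $X(e)$ by taking images, and we write $e_*$ for the induced map in homology. All homology groups $\Hm_i$ have coefficients in $\F_2$. For a graph $G$ we put $X(G):=X(B(G))$. Exchanging $A_0$ and $A_1$ defines an involution $x\mapsto -x$ of $X(G)$ which maps no simplex to itself. Maps commuting with the involution are called \emph{equivariant}.

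The order complex of a product of posets is homeomorphic to the product of the order complexes, and pointwise comparable order-preserving maps are homotopic~\cite{bjorner}. Hence taking products of sets defines a map $\mu\colon X(P)^k\to X(P^k)$, and for morphisms $e_1,\dots,e_k\colon P'\to P$ we have
\begin{equation}\label{eq:product}
X\big((e_1,\dots,e_k)\big)\simeq\mu\circ\big(X(e_1),\dots,X(e_k)\big).
\end{equation}
We will also use the K\"unneth formula and the Hopf trace formula~\cite{hatcher}, as well as the equivariant forms of cellular approximation and homotopy extension~\cite[Chapter~II]{dieck}.

Call a connected bigraph $Q$ \emph{minimal} if $X(Q)$ has non-zero reduced homology, but $X(Q')$ has zero reduced homology for every proper retract $Q'$ of $Q$. The reader may keep in mind the example $H=K_3$ and $Q=B(K_3)=C_6$, where $X(Q)$ is a circle.

\begin{lemma}\label{lem:minimal}
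Every minimal bigraph $Q$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $N_Q(x)\subseteq N_Q(y)$, then $x=y$.
\item $Q$ has an induced path $o_0'o_1o_0o_1'$, where $o_\sigma$ and $o'_\sigma$ have side $\sigma$.
\item Let $P\supseteq Q$ be a connected bigraph, let $z\colon Q\to P$ be a morphism onto a single edge, and let $f\colon P^k\to Q$ be a morphism with $f(x,\dots,x)=x$ for all $x\in V(Q)$. Then for some $i\in[k]$ the map $f_i(x):=f(z(x),\dots,z(x),x,z(x),\dots,z(x))$, with $x$ in position $i$, is an automorphism of $Q$.
\item Every morphism $f\colon Q^2\to Q$ with $f(x,x)=x$ for all $x$ is one of the two projections.
\end{enumerate}
\end{lemma}
\begin{proof}
An endomorphism of $Q$ that is not bijective has an idempotent power, whose image is a proper retract. Therefore it acts nilpotently on reduced homology.

(i) Suppose that $x\ne y$. Let $e$ be the endomorphism sending $x$ to $y$ and fixing all other vertices. The order-preserving map which adds $y$ to every pair containing $x$ lies above both $X(e)$ and the identity. So $e_*$ is the identity, which is not nilpotent, a contradiction.

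(ii) The bigraph $Q$ is not a single edge, as $X(Q)$ is not a point. By (i) it is not a larger star either, so some $o_1\in Q_1$ has two neighbors $o_0,o_0'$. By (i), $o_0$ has a neighbor $o_1'$ that is not adjacent to $o_0'$.

(iii) The map $X(z)$ is constant, say with value $p$. By~\eqref{eq:product}, $X(f_i)$ is homotopic to $x\mapsto X(f)\mu(p,\dots,p,x,p,\dots,p)$. Since $X(P)$ is connected, we may replace $p$ here by a point of $X(Q)$. Let $m\ge1$ be least with $\Hm_m(X(Q))\neq0$. By the K\"unneth formula, the diagonal $X(Q)\to X(Q)^k$ induces on $\Hm_m$ the sum of the maps induced by the $k$ axes. Thus $\sum_i(f_i)_*=\id$ on $\Hm_m(X(Q))$.

Suppose that no $f_i$ is bijective, and let $N$ exceed the number of endomorphisms of $Q$. In a composition of $N$ maps $f_i$, two initial segments coincide, say $u=uu'$. Then $u=u(u')^l$ for all $l$, and $u'$ is not bijective, so $u_*=0$ on $\Hm_m$. It follows that $(\sum_i(f_i)_*)^N=0$, a contradiction.

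(iv) By (iii) and symmetry, we may assume that $\alpha(x):=f(x,o_{s(x)})$ is an automorphism. Suppose that $y$ satisfies $f(x,y)=\alpha(x)$ for all $x$ on its side, and let $y'$ be a neighbor of $y$. Then each $f(x',y')$ is adjacent to all of $\alpha(N_Q(x'))=N_Q(\alpha(x'))$, and so equals $\alpha(x')$ by (i). As $Q$ is connected, $f(x,y)=\alpha(x)$ holds throughout. Taking $y=x$ gives $\alpha=\id$.
\end{proof}

Next we choose a minimal bigraph suited to $H$. For components $H',H''$ of $H$, call a morphism $e\colon B(H')\to B(H'')$ \emph{good} if some equivariant continuous map $X(H')\to X(H'')$ induces the same map in homology as $e$. Identities are good, and so are compositions of good morphisms.

\begin{lemma}\label{lem:choice}
There are a component $H_0$ of $H$ and a minimal bigraph $Q\subseteq B(H_0)$ with the following property. For every component $H'$ and every good morphism $e\colon B(H_0)\to B(H')$, there is a morphism $\rho\colon B(H)\to Q$ such that $\rho e$ is the identity on $Q$.
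\end{lemma}
\begin{proof}
The existence of a good morphism defines a preorder on the components of $H$. Let $H_0$ be maximal in it.

No good endomorphism of $B(H_0)$ is zero on reduced homology. Otherwise, some equivariant self-map of $X(H_0)$ would have Lefschetz number $1\in\F_2$. We may take this map to be cellular. Its chain maps commute with the involution, which groups the cells into pairs, so all their traces vanish in $\F_2$. This contradicts the Hopf trace formula.

Choose a good endomorphism $e_0$ of $B(H_0)$ whose image $Q^*$ has as few vertices as possible. Passing to a power, we may assume that $e_0$ is idempotent. By the previous paragraph, $X(Q^*)$ has non-zero reduced homology, so $Q^*$ has a retract $Q$ which is minimal.

Now let $e\colon B(H_0)\to B(H')$ be good. By the choice of $H_0$ there is a good morphism $e'\colon B(H')\to B(H_0)$. The good endomorphism $e_0e'ee_0$ maps into $Q^*$, and hence onto $V(Q^*)$. So $e_0e'e$ restricts to an automorphism $\alpha$ of $Q^*$. On $B(H')$, let $\rho$ be $\alpha^{-1}e_0e'$ followed by a retraction onto $Q$. On the rest of $B(H)$, let $\rho$ be a morphism onto an edge of $Q$.
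\end{proof}

Fix $H_0$ and $Q$ as in Lemma~\ref{lem:choice}, and a path $o_0'o_1o_0o_1'$ as in Lemma~\ref{lem:minimal}(ii). Subscripts of $o$ and $o'$ are read modulo $2$, and $o\colon Q\to Q$ denotes the morphism $x\mapsto o_{s(x)}$. The next lemma is the heart of the proof. It gives a graph in which every coloring is rigid somewhere, while every vertex has a monochromatic neighborhood in some coloring. Its proof uses the following classical result.

\begin{theorem}[Chevalley--Warning, cf.~\cite{serre}]\label{thm:cw}
If the degrees of some polynomials in $\F_2[\xi_1,\dots,\xi_t]$ have sum less than $t$, then the number of their common zeros in $\F_2^t$ is even.
\end{theorem}

\begin{lemma}\label{lem:frame}
There are a graph $F$, an integer $t\ge2$, $H_0$-colorings $\gamma_1,\dots,\gamma_t$ of $F$ and injective homomorphisms $q_1,\dots,q_t\colon Q\to F$ with the following properties.
\begin{enumerate}[label=(\roman*)]
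\item $\gamma_jq_j=\pi$ for all $j$, and $\gamma_iq_j=\pi o$ for $i\ne j$.
\item For every $u\in V(F)$ there are $j\in[t]$ and $\varepsilon\in\Z_2$ such that $u\notin q_j(Q)$, and $\gamma_j$ maps $u$ to $\pi(o_\varepsilon)$ and all neighbors of $u$ to $\pi(o_{\varepsilon+1})$.
\item For every $H$-coloring $\psi$ of $F$ there are $j\in[t]$ and a morphism $\rho\colon B(H)\to Q$ with $\rho\circ\widehat{\psi q_j}=\id$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $X:=X(H_0)$, let $\nu$ be its dimension, let $\beta$ be the total dimension of the homology of $X(H)$, and put $t:=\nu\beta^2+\nu+2$. Form $H^+$ from $H_0$ by adding two vertices $z_0,z_1$ and the edges $\pi(o_1)z_0$ and $z_0z_1$. Let $\lambda\colon H^+\to H_0$ fix $H_0$ and send $z_\sigma$ to $\pi(o_\sigma)$.

Let $F$ be the subgraph of $(H^+)^t$ induced by the tuples with at least one coordinate in $\{z_0,z_1\}$, and put $\gamma_j(u):=\lambda(u_j)$. For $I\subsetneq[t]$, define $q_I\colon B(H_0)\to F$ by letting the $i$-th coordinate of $q_I(x)$ be $\pi(x)$ if $i\in I$, and $z_{s(x)}$ otherwise. Let $q_j$ be the restriction of $q_{\{j\}}$ to $Q$. Then $q_j$ is injective and (i) holds. For (ii), choose $j$ and $\varepsilon$ with $u_j=z_\varepsilon$.

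To prove (iii), let $Y:=X(H^+)\supseteq X$, let $p:=(\{z_0\},\{z_1\})\in Y$, and let $W\subseteq Y^t$ consist of the points with at least one coordinate in $\{p,-p\}$. The map $\mu$ sends $W$ into $X(F)$, so $\psi$ gives an equivariant map $\Psi:=X(\psi)\mu\colon W\to X(H)$. The pair $(Y^t,W)$ is the $t$-fold product of the pair $(Y,\{p,-p\})$, whose homology vanishes in degree $0$. By the relative K\"unneth formula, $\Hm_i(Y^t,W)=0$ for $i<t$. Hence the inclusion $\iota\colon W\to Y^t$ induces isomorphisms in degrees at most $\nu$. In particular $W$ is connected, and $\Psi$ maps it into $X(H')$ for a single component $H'$ of $H$.

For $I\subseteq[t]$, let $\delta_I\colon X\to Y^t$ be the inclusion in the coordinates in $I$, and constantly $p$ in the others. Consider the linear maps
\[
\Lambda(I):=\Psi_*\circ\iota_*^{-1}\circ(\delta_I)_*\colon\ \Hm_*(X)\to\Hm_*(X(H')).
\]
If $I\ne[t]$, then $\delta_I$ maps into $W$, and $\mu\delta_I$ is homotopic to $X(\hat q_I)$ within $X(F)$, as in~\eqref{eq:product}. So in this case $\Lambda(I)$ is induced by the morphism $\widehat{\psi q_I}\colon B(H_0)\to B(H')$.

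We claim that $\Lambda([t])$ is induced by an equivariant map. The diagonal $\delta_{[t]}$ is homotopic to an equivariant map $\delta'$ which is cellular for the product cell structure on $Y^t$. As $t>\nu$, every point in the image of $\delta'$ has a coordinate which is a vertex of $Y$. There is also an equivariant map $\kappa\colon Y\to Y$, homotopic to the identity, which sends all vertices into $\{p,-p\}$: move one vertex of every orbit along a path to $p$, move its partner along the mirrored path, and extend this homotopy equivariantly. Applying $\kappa$ to every coordinate of $\delta'$ gives an equivariant map $\delta''\colon X\to W$ with $\iota\delta''\simeq\delta_{[t]}$. Thus $\Lambda([t])=(\Psi\delta'')_*$, as claimed.

Now let $\xi\in\F_2^t$ be the indicator vector of $I$. Let $\theta_0$ and $\theta_1$ be the maps in homology induced by a constant map $X\to Y$ and by the inclusion. By the K\"unneth formula, $(\delta_I)_*$ is the map induced by the diagonal $X\to X^t$, followed by
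\[
\bigotimes_{i=1}^t\big(\theta_0+\xi_i(\theta_1-\theta_0)\big).
\]
The map $\theta_1-\theta_0$ vanishes in degree $0$, and a tensor of homogeneous classes of total degree at most $\nu$ has at most $\nu$ factors of positive degree. So each of the at most $\beta^2$ matrix entries of $\Lambda(I)$ is a polynomial of degree at most $\nu$ in $\xi$. By Theorem~\ref{thm:cw}, the number of sets $I$ with $\Lambda(I)=\Lambda([t])$ is even. Hence there is such a set $I\neq[t]$, and for it the morphism $e:=\widehat{\psi q_I}$ is good.

Lemma~\ref{lem:choice} gives $\rho\colon B(H)\to Q$ with $\rho e=\id$ on $Q$. In particular $e$ is injective on $Q$, so $I\neq\emptyset$. Define a morphism $f\colon B(H^+)^{I}\to Q$ as follows: extend a tuple of side $\sigma$ by $z_\sigma$ in the coordinates outside $I$, which yields a vertex $u$ of $F$, and map it to $\rho(\psi(u),\sigma)$. Then $f(x,\dots,x)=x$ on $Q$. By Lemma~\ref{lem:minimal}(iii), there is $j\in I$ such that $\rho\circ\widehat{\psi q_j}$ is an automorphism of $Q$. Composing $\rho$ with its inverse proves (iii).
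\end{proof}

We now refine the choice of $j$ to a choice of a row and a column. Since $H_0$ is connected and not bipartite, we can fix $D\ge1$ such that any two of its vertices, equal or not, are joined by a walk of length exactly $D$. A \emph{test} is a triple $\tau=(j,\varepsilon,m)\in[t]\times\Z_2\times\{0,\dots,D\}$. Suppose that every test has its own sets of at least two \emph{rows} and at least two \emph{columns}. Rows and columns are the two \emph{kinds} of \emph{lines}. A \emph{state} is a triple $\omega=(\tau,a,b)$, where $a$ is a row and $b$ is a column of $\tau$. We call $j$ the \emph{index} of $\tau$, of its lines and of its states. From now on, implicit constants depend only on $H$ and the objects already fixed.

\begin{lemma}\label{lem:selector}
If there are $N$ lines in total, then there is a graph $\Gamma$ with $O(N)$ vertices and maximum degree $O(1)$, containing disjoint induced copies $Q_\ell$ of $Q$, one for every line $\ell$, such that the following hold.
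\begin{enumerate}[label=(\roman*)]
\item For every state $\omega=(\tau,a,b)$ there is an $H_0$-coloring $\gamma_\omega$ of $\Gamma$ which equals $\pi$ on $Q_a$ and $Q_b$, and $\pi o$ on all other $Q_\ell$.
\item Every $u\in V(\Gamma)$ can be given a \emph{home} $(j,\varepsilon)\in[t]\times\Z_2$ such that, for all states $\omega$ of index $j$, the coloring $\gamma_\omega$ maps $u$ to $\pi(o_\varepsilon)$ and all its neighbors to $\pi(o_{\varepsilon+1})$. If $u\in V(Q_\ell)$, then $\varepsilon$ is the side of $u$, and $j$ is not the index of $\ell$.
\item For every $H$-coloring $\psi$ of $\Gamma$ there are a state $(\tau,a,b)$ and a morphism $\rho\colon B(H)\to Q$ such that $\rho\hat\psi$ is the identity on both $Q_a$ and $Q_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
A \emph{port} is an injective homomorphism from $Q$ to the graph being built. To \emph{link} ports $q,q'$ means to add the edges $q(x)q'(y)$ for all ordered pairs $(x,y)$ of adjacent vertices of $Q$.

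A \emph{selector} for a finite set is built from a rooted binary tree whose leaves are the elements of the set. Every leaf gets a new copy of $Q$, which is its input port. Every inner node gets a new copy of $Q^2$, with input port $x\mapsto(x,x)$ and output ports $x\mapsto(x,o(x))$ and $x\mapsto(o(x),x)$. The two output ports are linked to the input ports of the two children. The input port of the selector is that of its root. A selector is a bigraph in the obvious way.

Start with $F$. For each $j$, link $q_j$ to the input port of a selector for the tests of index $j$. For each test $\tau$, link its leaf to the input ports of two further selectors, one for its rows and one for its columns. This is $\Gamma$, and $Q_\ell$ is the copy at the leaf $\ell$.

Let $\omega=(\tau,a,b)$ have index $j$. Color $F$ by $\gamma_j$. Map the copies at the leaves $\tau,a,b$ identically to $Q$. At every inner node on the way from a root to one of these leaves, use the projection $Q^2\to Q$ that is the identity on the output port leading to the leaf; on the other output port it equals $o$. Map each remaining vertex of side $\sigma$ to $o_\sigma$, and finally apply $\pi$ on all selectors. Any two linked ports are then both colored by $\pi$ or both by $\pi o$. So this is an $H_0$-coloring $\gamma_\omega$, and (i) holds.

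A vertex of $F$ gets the home provided by Lemma~\ref{lem:frame}(ii). A vertex of side $\varepsilon$ in one of the selectors belonging to the index $j'$ gets a home $(j,\varepsilon)$ with $j\ne j'$. In a state of index $j$, these selectors and the port $q_{j'}$ are colored by $\pi o$, and (ii) follows.

For (iii), take $j$ and $\rho$ from Lemma~\ref{lem:frame}(iii). Call a port $q$ \emph{active} if $\rho\circ\widehat{\psi q}=\id$, so that $q_j$ is active. By Lemma~\ref{lem:minimal}(i), a port linked to an active port is active. By Lemma~\ref{lem:minimal}(iv), an inner node with an active input port has an active output port. Following active ports, we reach a test $\tau$, and then a row and a column of $\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $|Q|$ for the order of $Q$. Fix $\eta>0$ with $\eta\le1/|V(H)|$ and $2^{|Q|}(2|Q|^2\eta)^{1/8}\le1$, and let $C\ge8/\eta^2$ be sufficiently large. Then $d\ge C$ is large as well.

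\medskip\noindent\textbf{The grids.}
Let $K:=2t(D+1)$ be the number of tests, and put
\[
T:=\big\lfloor\sqrt{n/(K+1)}\big\rfloor,\qquad M:=\lfloor T/d^{2D+2}\rfloor.
\]
As $n\ge d^{Cg}$, we have $T\ge d^{(4D+6)g}$, and consequently
\begin{equation}\label{eq:sizes}
d^{(3D+5)g}\le\eta M/4\qquad\text{and}\qquad n\le M^3.
\end{equation}
We give every test a rectangular grid whose two dimensions are at least $T$ and at most $O(T)$, with exactly $n$ cells in total. To do so, note that $n-KT^2-T\ge T(T-1)$ can be written as $Tu+(T+1)v$ with integers $u,v\ge0$. Take one $T\times(T+u)$ grid, one $(T+1)\times(T+v)$ grid, and $K-2$ grids of size $T\times T$.

The columns of a test are those of its grid, while every row of the grid is split into $d$ rows of the test. Thus every cell has one column and $d$ rows, and every state belongs to exactly one cell. Let $\Gamma$ be the graph from Lemma~\ref{lem:selector} for these $O(dT)$ lines.

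\medskip\noindent\textbf{The templates.}
A vertex will be connected to the copies $Q_\ell$ of its lines through a tree, and the vertices of this tree need cells and trees of their own. The following finite templates close this recursion.

Put $L:=2D+1$. For $\varepsilon\in\Z_2$ we define a rooted tree $\mathcal T_\varepsilon$ of depth $L$. Every non-root node has a \emph{kind} (row or column), a \emph{level} in $\{0,\dots,D\}$ and a \emph{label} in $V(Q)$. Labels at depth $i$ have side $\varepsilon+i$. The children of a node are given by the following two rules together.
\begin{itemize}
\item A node of depth $m\le D$ has \emph{starting children} of level $m$: one of row kind, with label $o'_{\varepsilon+m+1}$, and one of column kind for every label in $N_Q(o'_{\varepsilon+m})$.
\item A non-root node with label $x$ and depth less than $L$ has one \emph{continuing child} for every label in $N_Q(x)$. These children inherit its kind and level.
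\end{itemize}
Extend $\Gamma$ to a graph $\Gamma^+$ as follows. For every line $\ell$ of a test $(j,\varepsilon,m)$, and every node $u$ of $\mathcal T_\varepsilon$ of depth $i>D$, level $m$ and the same kind as $\ell$, add a vertex $(\ell,u)$. Join it to $(\ell,u')$ for all children $u'$ of $u$. If $i=L$ and $u$ has label $x$, join it to the copy of $N_Q(x)$ in $Q_\ell$. Give $(\ell,u)$ a home $(j',\varepsilon+i)$ with $j'\neq j$. The graph $\Gamma^+$ has $O(dT)$ vertices and maximum degree $O(1)$.

\medskip\noindent\textbf{The vertices of $G$.}
Replace every vertex of $\Gamma^+$ by a \emph{cloud} of $M$ vertices, which inherit its home. We write $Q_\ell(x)$ for the cloud of the copy of $x$ in $Q_\ell$. The cloud of $(\ell,u)$ is a \emph{tail cloud} of the test of $\ell$, and its vertices have line $\ell$ and node $u$. Some edges of $G$ will be specified by \emph{requests} of a vertex for a number of neighbors in a cloud, to be chosen later. First, every cloud vertex requests $d$ neighbors in each cloud adjacent to its own in $\Gamma^+$.

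Next, from every cloud vertex, with home $(j,\varepsilon)$ say, we grow a private tree of depth $D$, which is also said to have home $(j,\varepsilon)$. Its vertices correspond to nodes of $\mathcal T_\varepsilon$, with the root corresponding to the root. We proceed by increasing depth. A vertex $h$ of depth $m\le D$ is placed in an unoccupied cell of the test $(j,\varepsilon,m)$. It then receives the following children, each of which has a node and a line:
\begin{itemize}
\item for each of the $d$ rows $a$ of its cell, $r$ children with line $a$, whose node is the starting child of row kind;
\item for each starting child of column kind, $d$ children with this node, whose line is the column of the cell;
\item for each continuing child, $d$ children with this node and with the line of $h$.
\end{itemize}
For $m<D$ these children are new vertices adjacent to $h$. For $m=D$ they are instead requested from the tail clouds with the appropriate line and node. Every private tree has $O(d^{2D})$ vertices, so together they have $O(d^{2D+1}TM)=O(T^2/d)$ vertices. Hence we never run out of cells.

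Finally, we put a new vertex, called a \emph{filler}, in every cell that is still empty. Consider a filler in a test $(j,\varepsilon,m)$, let $\sigma:=\varepsilon+m$, and let $b$ be its column. For each of its rows $a$ it requests $r$ neighbors in $Q_a(o'_{\sigma+1})$, and for each $x\in N_Q(o'_\sigma)$ it requests $d$ neighbors in $Q_b(x)$. We call these neighbors its children with line $a$ and line $b$, respectively.

There are now exactly $n$ vertices, one in every cell. A vertex placed in the test $(j,\varepsilon,m)$ is said to have \emph{side} $\varepsilon+m$. This agrees with the side of $x$ on $Q_\ell(x)$, and with the side of the label on every vertex that has one. For a vertex $h$ and a row $a$ of its cell, let $S(h,a)$ be the star formed by $h$ and its $r$ children with line $a$. These stars form $\mathcal S$, and (i) holds.

\medskip\noindent\textbf{The requested edges.}
Starting from the forest of private trees, we add the requested edges one at a time, in a fixed order. When a vertex $h$ needs a neighbor in a cloud, we choose it uniformly among the vertices of the cloud that are at distance at least $g$ from $h$ and have been chosen fewer than $d^{3D+4}$ times. The resulting graph $G$ has girth greater than $g$.

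In every step, at most $\eta M/2$ vertices of the cloud are excluded. Indeed, all degrees stay below $d^{3D+5}$, so by~\eqref{eq:sizes} the first condition excludes at most $\eta M/4$ vertices. A line belongs to $O(T)$ cells, and a vertex has $O(d)$ children with any given line. Hence the total number of neighbors requested in one cloud is $O(dM+Td^{D+1})=O(d^{3D+3}M)$, and the second condition excludes only $O(M/d)$ vertices. We claim that the following hold with positive probability.
\begin{enumerate}[label=(P\arabic*)]
\item Any two sets of at least $\eta M$ vertices, taken from two adjacent clouds, are joined by at least $\eta^2dM/4$ edges.
\item For every line $\ell$, every non-empty set $Z\subseteq\bigcup_xQ_\ell(x)$ with $|Z|\le|Q|^2\eta M$ spans fewer than $d|Z|/4$ edges.
\end{enumerate}
For (P1), the first set requests at least $\eta dM$ neighbors in the second cloud. Given the past, each of them lies in the second set with probability at least $\eta/2$. By Chernoff's bound and a union bound, (P1) fails with probability at most $n^24^M\exp(-\eta^2dM/16)<1/2$.

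For (P2), let $|Z|=z$. At most $|Q|dz$ steps can create an edge inside $Z$, and each does so with conditional probability at most $2z/M$. By the choice of $\eta$, the set $Z$ violates (P2) with probability at most $2^{|Q|dz}(2z/M)^{dz/4}\le(2z/M)^{dz/8}$. As $(2z/M)^z$ is decreasing in the range considered, (P2) fails with probability at most
\[
n\sum_{1\le z\le|Q|^2\eta M}\Big(\frac{3|Q|M}{z}\Big)^z\Big(\frac{2z}{M}\Big)^{dz/8}\le n\sum_{1\le z\le|Q|^2\eta M}\Big(\frac{2z}{M}\Big)^{dz/16}\le M^4\Big(\frac2M\Big)^{d/16}<\frac12 .
\]
We fix an outcome $G$ satisfying (P1) and (P2).

\medskip\noindent\textbf{Verification of (ii).}
Consider a star $S(h^*,a)$. Let $h^*$ lie in the test $\tau=(j,\varepsilon,m)$ and in the column $b$, and put $\omega:=(\tau,a,b)$ and $\sigma:=\varepsilon+m$. When we use a vertex $x$ of $Q$ as a color, we mean $\pi(x)$. Color $G$ as follows.
\begin{enumerate}[label=(\alph*)]
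\item The clouds coming from $\Gamma$ are colored according to $\gamma_\omega$.
\item All fillers, the tail clouds of the tests not of the form $(j,\varepsilon,\cdot)$, and the private trees with home $(j,\varepsilon+1)$ are colored by sides: a vertex of side $\sigma'$ gets $o_{\sigma'}$.
\item Consider a vertex in a private tree with home $(j,\varepsilon)$, or in a tail cloud of a test $(j,\varepsilon,\cdot)$. Let $u$ be its node in $\mathcal T_\varepsilon$, of depth $i$. If the path from the root to $u$ has no node of level $m$, the vertex gets $o_{\varepsilon+i}$. Otherwise, the nodes of level $m$ on this path have depths $m+1,\dots,k$ for some $k\le i$. Let $x_{m+1},\dots,x_k$ be their labels. Put $x_m:=o_\sigma$ if they are of row kind and $x_m:=o'_\sigma$ if they are of column kind, and put $x_l:=o_{\varepsilon+l}$ for all integers $l<m$. Then $(x_l)_{l\le k}$ is a walk in $Q$. The vertex gets the color
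\[
\begin{cases}
x_i&\text{if $k=i$ and its line is $a$ or $b$,}\\
x_{\min\{i-2,\,2D-i\}}&\text{if $k=i$ and its line is neither $a$ nor $b$,}\\
x_{2k-i}&\text{if $k<i$.}
\end{cases}
\]
\item In a private tree with home $(j',\varepsilon')$, where $j'\ne j$, the root has already been colored as a cloud vertex. Take a walk of length $D$ in $H_0$ from its color to $\pi(o_{\varepsilon'+D})$, and color the layers of the tree along this walk.
\item Finally, recolor with $o'_\sigma$ all vertices placed in the column $b$ of $\tau$.
\end{enumerate}
The rules (a)--(c) are consistent: a cloud vertex with home $(j,\varepsilon')$ gets $o_{\varepsilon'}$ both as a member of its cloud and as the root of its tree.

Call an edge \emph{special} if it joins a vertex placed in $\tau$ to one of its children with line $a$ or $b$. We first check that before step (e), all other edges are mapped to edges of $H$. This is clear for the edges coming from $\Gamma$. By Lemma~\ref{lem:selector}(i), it also holds for the non-special edges at fillers, and for the edges belonging to the trees and tail clouds in (b) and (d), including their edges to the clouds $Q_\ell(x)$.

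So consider an edge belonging to (c), from a node $u$ of depth $i$ to a child $u'$.
\begin{itemize}
\item If the path to $u'$ has no node of level $m$, the colors are $o_{\varepsilon+i}$ and $o_{\varepsilon+i+1}$.
\item If $u'$ is the first node of level $m$ on the path, then $i=m$. As the edge is not special, the colors are $o_\sigma$ and $x_{m-1}=o_{\sigma+1}$.
\item If $u$ and $u'$ both have level $m$, then the two ends have the same line, and their colors are consecutive terms of the walk.
\item If $u$ has level $m$ and $u'$ does not, then $i\le D$. The first color is $x_i$ or $x_{i-2}$, and the second is $x_{i-1}$.
\item In the remaining case, the colors are $x_{2k-i}$ and $x_{2k-i-1}$.
\end{itemize}
A tail vertex with line $a$ or $b$ whose node has depth $L$ is colored by its label, and its neighbors in the clouds of $Q_a$ or $Q_b$ are colored by neighbors of this label. Any other tail vertex in (c) with a node of depth $L$ gets $o_{\varepsilon+L}$, because $2D-L<0$, and $k<L$ implies $k\le D$. Its copy $Q_\ell$ is colored by $o$, so its edges to this copy are properly colored too.

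Now let $h$ be placed in $\tau$. Before step (e), it has color $o_\sigma$, and all its neighbors along non-special edges have color $o_{\sigma+1}$. For its parent and its children, we have just seen this. It has other neighbors only if it is a cloud vertex with home $(j,\varepsilon)$. The edges coming from $\Gamma$ are then covered by Lemma~\ref{lem:selector}(ii). Further edges occur only if $h$ lies in a tail cloud or in a cloud $Q_\ell(x)$, for a line of index $j'\ne j$. They lead to tail clouds, clouds of $Q_\ell$, fillers or tree vertices of depth $D$ that belong to the index $j'$, and all of these are colored by their sides.

In particular, the vertices placed in $\tau$ are pairwise non-adjacent, since their children are placed in other tests. As $o'_\sigma$ is adjacent to $o_{\sigma+1}$, step (e) keeps all non-special edges properly colored. A special edge with line $b$ joins the color $o'_\sigma$ to a color in $N_Q(o'_\sigma)$. A special edge with line $a$ joins $o_\sigma$ to $o'_{\sigma+1}$, unless its end in $\tau$ also lies in the column $b$, that is, unless it belongs to $S(h^*,a)$. So we have an $H$-coloring of $G-E(S(h^*,a))$.

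\medskip\noindent\textbf{Verification of (iii).}
Let $R$ be as in (iii), so that $\Delta(R)\le\eta^2d/8$. Suppose that $\psi$ is an $H$-coloring of $G-R$. At most $\eta^2dM/8$ edges of $R$ meet any one cloud. Hence any two sets as in (P1) are joined by an edge of $G-R$. It follows that choosing a most frequent color in every cloud gives an $H$-coloring of $\Gamma$. Take a state $(\tau,a,b)$ and a morphism $\rho$ for it from Lemma~\ref{lem:selector}(iii). For a vertex $v$ of side $\sigma'$, put $\varphi(v):=\rho(\psi(v),\sigma')$. Then $\varphi$ maps every edge of $G-R$ between vertices of different sides to an edge of $Q$.

Let $\ell\in\{a,b\}$. For each $x$, at least $\eta M$ vertices $v\in Q_\ell(x)$ satisfy $\varphi(v)=x$. Let $Z$ be the set of vertices, over all $x$, for which this fails. Given $y\ne x$ on the side of $x$, Lemma~\ref{lem:minimal}(i) provides a neighbor $x'$ of $x$ that is not adjacent to $y$. A vertex of $Q_\ell(x)$ with value $y$ has no neighbor in $G-R$ among the vertices of $Q_\ell(x')$ with value $x'$. This has two consequences. First, by (P1), there are fewer than $\eta M$ such vertices, so $|Z|\le|Q|^2\eta M$. Second, each of them has at least $d-\Delta(R)\ge d/2$ neighbors in $Z$, so $Z$ spans at least $d|Z|/4$ edges. By (P2), $Z$ is empty.

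Next, every tail vertex and every tree vertex with line $\ell$ is mapped by $\varphi$ to its label. This follows by downward induction on the depth of its node. If the label is $x$, then for every $y\in N_Q(x)$ the vertex has at least $d$ neighbors already known to have value $y$. At least one of these edges is not in $R$, and so Lemma~\ref{lem:minimal}(i) forces the value $x$.

Finally, let $h$ be the vertex whose cell has the row $a$ and the column $b$, and let $\sigma$ be its side. By the same argument, its children with line $b$ force $\varphi(h)=o'_\sigma$. Its children with line $a$ have value $o'_{\sigma+1}$, and some edge of $S(h,a)$ is not in $R$. But $o'_\sigma$ and $o'_{\sigma+1}$ are not adjacent in $Q$. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:vertex} and~\ref{thm:edge}]
Let $C$ be as in Theorem~\ref{thm:main}, and put $d:=\lfloor n^{1/(Cg)}\rfloor$. If $c>0$ is small enough in terms of $C$, then $n\ge c^{-g}$ implies $d/C\ge n^{c/g}\ge1$.

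For Theorem~\ref{thm:vertex}, apply Theorem~\ref{thm:main} with $r=d$. A set $R$ with $\Delta(R)\le d/C$ contains no star of $\mathcal S$, so $G-R$ is not $H$-colorable; in particular, neither is $G$. Every vertex $v$ is the center of some $S\in\mathcal S$, and $G-v$ is a subgraph of the $H$-colorable graph $G-E(S)$.

For Theorem~\ref{thm:edge}, take $r=1$, and let $G'$ be a minimal subgraph of $G$ that is not $H$-colorable. By (ii), $G'$ contains the edge of every star of $\mathcal S$. By (i), it therefore has $n$ vertices and minimum degree at least $d$.
\end{proof}

\end{document}
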